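\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[top=3cm,bottom=3cm,left=3.3cm,right=3.3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\id}{\mathrm{id}}
\newcommand{\slrk}{\mathrm{slrk}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\ustr}{\underline{\mathrm{str}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
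\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\title{Explicit cubics of asymptotically maximal strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A general form of degree $d\geq 3$ in $N$ variables has strength $N-o(N)$, but the lower bounds known for explicit forms stop at about $N/2$, the limit of the singular locus method. We close this gap for cubics. We construct, in deterministic polynomial time, cubic forms with coefficients in $\{0,1\}$ whose strength and border strength over $\bbC$ are $N-O(N^{1-\delta})$, for a constant $\delta>0$. In every degree $d\geq 3$ we obtain a bound of the same shape for the slice rank. These results follow from a mixing theorem: restricting one of our forms to any linear subspace $L$ multiplies its squared norm by $(\dim L/N)^d$, up to a polynomially small error. In particular, the forms are asymptotically as far as possible from every secant variety of the variety of forms with a linear factor. The proof bounds the norms of all restrictions of a sparse form in terms of the approximate symmetries of its support, and excludes such symmetries using non-malleable extractors.
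\end{abstract}

\maketitle

\section{Introduction}

Strength measures how far a homogeneous polynomial is from being reducible. It governs the distribution of integral zeros \cite{Sch85}, it underlies the proof of Stillman's conjecture \cite{AH20}, and it is bounded on every proper closed family of forms that is functorial in the variables \cite{BDE19}. It also gives lower bounds for algebraic branching programs \cite{Kum19,GGIL22}. In that setting one needs to prove that a \emph{given} form has large strength, and knowing the generic value does not help. This paper is about that problem.

Let $f$ be a complex form of degree $d$ in $N$ variables. Its \emph{strength} $\str(f)$ is the least number of summands in an identity
\[
f=g_1h_1+\cdots+g_rh_r
\]
with $g_i,h_i$ homogeneous of positive degree. Its \emph{slice rank} $\slrk(f)$ is defined in the same way with all $g_i$ linear. The two invariants agree for cubics. They also agree for general forms \cite{BBOV23}, and for fixed $d\geq3$ their generic value is $N-\Theta(N^{1/(d-1)})$ \cite{DM98}. For cubics it is $N-(1+o(1))\sqrt{6N}$.

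We call a sequence of forms of fixed degree \emph{explicit} if the form in $N$ variables has integer coefficients and can be written down by a deterministic algorithm in time polynomial in $N$. This rules out imitating genericity with transcendental or doubly exponentially large coefficients. The standard lower bound for an explicit form is half the codimension of its singular locus, which never exceeds $\lceil N/2\rceil$. Flavi, Gesmundo, Oneto and Ventura draw attention to the gap between this bound and the generic value in \cite[Section~2.1]{FGOV25}. Their determinantal equations for forms of strength $r$ require $N\geq 2r+1$, so they apply in the same range. We go beyond this range, with three results.
\begin{itemize}[leftmargin=\parindent]
\item There are explicit cubic forms with coefficients in $\{0,1\}$ whose strength and border strength are $N-O(N^{1-\delta})$, for a constant $\delta>0$. Equivalently, these cubics vanish on no complex linear subspace of dimension larger than $O(N^{1-\delta})$. For every $d\geq3$ there are explicit forms of degree $d$ with slice rank $N-O(N^{1-\delta})$, where $\delta$ depends on $d$. See Corollary~\ref{cor: strength}.
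\item The restriction of one of these forms $f$ to \emph{every} subspace $L$ has the norm that one expects for a random subspace:
\[
\|f|_L\|^2=\Bigl(\bigl(\tfrac{\dim L}{N}\bigr)^d+O(N^{-d\delta})\Bigr)\|f\|^2 .
\]
The same holds for the polarization of $f$ on any product of $d$ subspaces. See Theorem~\ref{thm: main}.
\item For all $r$ simultaneously, the distance from $f/\|f\|$ to the cone of forms of slice rank at most $r$ is the largest possible for a form of norm one, up to a polynomially small error. See Corollary~\ref{cor: distance}.
\end{itemize}

The closest earlier results are due to Gesmundo, Ghosal, Ikenmeyer and Lysikov \cite{GGIL22}. They improve the singular locus bound for slice rank by one, and obtain the value $N/2+1$ for certain Shioda polynomials. More recently, Chen and Zhao \cite{CZ26} used Chow rings to prove that the $p\times p$ determinant has strength $p$ when $p$ is prime. This is far larger than the singular locus bound for that form, but it is only the square root of the number of variables. We know of no earlier explicit complex forms, of any degree, with strength at least $(1/2+\eps)N$ for a fixed $\eps>0$. Over finite fields, Ben-Sasson and Kopparty \cite{BK12} constructed cubic affine dispersers for dimension about $2N/5$; their result concerns only subspaces defined over the ground field.

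Our method is Hermitian. We take $f$ to be the sum of the monomials indexed by the edges of a sparse hypergraph. Then $\|f|_L\|^2$ is a sum, over pairs of edges, of products of entries of the orthogonal projection onto $L$. The diagonal terms give the expected value if the hypergraph is an expander, in the spirit of \cite{FW95}. The other terms can cancel them. For example, if the hypergraph has an automorphism of order two without fixed points, then its cubic vanishes on the $(-1)$-eigenspace, which has dimension $N/2$. In Section~\ref{sec: inequality} we show that, under expansion and codegree hypotheses, approximate symmetries of the hypergraph are the only source of cancellation. This reduces a statement about all points of a Grassmannian to a statement about permutations.

In Section~\ref{sec: hypergraph} we construct a hypergraph without approximate symmetries. The construction builds on ideas of Goldreich and Wigderson \cite{GW22}, who obtained robustly asymmetric graphs both from permutations that expand on pairs and from non-malleable extractors. We need a stronger form of asymmetry than theirs: a permutation may send only a polynomially small fraction of the edges to other edges. The two external results used in the construction are Weil's bound for character sums and Li's non-malleable extractor \cite{Li23}. No computer calculation is used.

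\section{Preliminaries}\label{sec: preliminaries}

Let $\Gamma$ be a set with $N$ elements and let $V$ be the complex vector space with basis $\{x_u:u\in\Gamma\}$. Elements of $S^dV$ are forms of degree $d$ on $V^*=\bbC^\Gamma$, which carries its standard Hermitian product. For a function $\alpha$ on a finite set, $\sum\alpha$ is the sum of its values, and $\|\alpha\|_1$, $\|\alpha\|_2$ are taken with respect to counting measure. Constants implied by $O(\cdot)$ depend only on $d$.

\subsection{Slice rank and norms of restrictions}

Let $\calR^1\subseteq\calR^\bullet\subseteq\bbP S^dV$ be the varieties of forms with a linear factor and of reducible forms. The \emph{border strength} $\ustr(f)$ is the least $r$ such that $[f]$ lies on the secant variety $\sigma_r(\calR^\bullet)$. A form lies in an ideal generated by linear forms exactly when it vanishes on their common zero set. Together with the properness of the Grassmannian, this gives the following standard fact.

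\begin{proposition}[{see \cite[Proposition~2.2]{DES17}}]\label{prop: fano}
For $f\in S^dV$, the slice rank of $f$ is the least codimension of a subspace $L\subseteq V^*$ with $f|_L=0$. The forms of slice rank at most $r$ make up the affine cone over $\sigma_r(\calR^1)$. In particular, $\ustr(f)=\str(f)=\slrk(f)$ when $d=3$.
\end{proposition}

Let $\bfL=(L_1,\dots,L_d)$ be a tuple of subspaces of $V^*$. For $d$-linear forms $T,T'$ on $V^*$, set
\[
\langle T,T'\rangle_{\bfL}=\sum_{b_1,\dots,b_d}T(b_1,\dots,b_d)\,\overline{T'(b_1,\dots,b_d)},
\qquad \|T\|_\bfL^2=\langle T,T\rangle_\bfL,
\]
where $b_l$ runs over an orthonormal basis of $L_l$. We omit $\bfL$ when every $L_l$ equals $V^*$. The seminorm $\|T\|_\bfL$ is at most $\|T\|$, and it vanishes exactly when $T$ is zero on $L_1\times\cdots\times L_d$.

We identify a form $f$ with the symmetric $d$-linear form $T$ such that $T(v,\dots,v)=f(v)$. Then $\|f\|$ is the Bombieri norm: in multi-index notation,
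\begin{equation}\label{eq: bombieri}
\Bigl\|\sum_I c_Ix^I\Bigr\|^2=\frac1{d!}\sum_I I!\,|c_I|^2 .
\end{equation}
We write $\|f|_L\|$ for $\|f\|_{(L,\dots,L)}$.

For $e=(e_1,\dots,e_d)\in\Gamma^d$, let $T_e=x_{e_1}\otimes\cdots\otimes x_{e_d}$. If $P_l$ is the matrix of the orthogonal projection onto $L_l$, then
\begin{equation}\label{eq: gram}
\langle T_e,T_{e'}\rangle_\bfL=\prod_{l=1}^dP_l(e_l,e'_l).
\end{equation}
Every orthogonal projection $P$ satisfies
\begin{equation}\label{eq: rows}
\sum_{u'}|P(u,u')|^2=\sum_{u'}|P(u',u)|^2=P(u,u)\leq1 .
\end{equation}

\subsection{Expansion along polynomial curves}

Let $F$ be a finite field of characteristic $p$ and let $U$ be a finite-dimensional $F$-vector space. We call a polynomial map $\nu\colon F\to U$ of degree less than $p$ \emph{nondegenerate} if $\ell\circ\nu$ is a nonconstant polynomial for every nonzero linear form $\ell$ on $U$.

\begin{lemma}\label{lem: weil}
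Let $\nu\colon F\to U$ be nondegenerate of degree $D<p$, and let $\alpha,\beta\colon U\to\bbR$. Put $\beta_\nu(u)=|F|^{-1}\sum_{t\in F}\beta(u+\nu(t))$. Then
\[
\Bigl\|\beta_\nu-\frac{\sum\beta}{|U|}\Bigr\|_2\leq \frac{D\|\beta\|_2}{\sqrt{|F|}},
\qquad
\Bigl|\sum_{u}\alpha(u)\beta_\nu(u)-\frac{\sum\alpha\sum\beta}{|U|}\Bigr|\leq\frac{D\|\alpha\|_2\|\beta\|_2}{\sqrt{|F|}} .
\]
\end{lemma}

\begin{proof}
Fix a nontrivial additive character $\psi$ of $F$. The characters $\psi\circ\ell$ of $U$ are an orthogonal eigenbasis for $\beta\mapsto\beta_\nu$, with eigenvalues $|F|^{-1}\sum_t\psi(\ell(\nu(t)))$. For $\ell\neq0$ these have absolute value at most $D|F|^{-1/2}$, by Weil's bound \cite[Theorem~5.38]{LN97}. This proves the first inequality, and the second follows by Cauchy--Schwarz.
\end{proof}

\subsection{Non-malleable colorings}

Two-source non-malleable extractors were introduced by Cheraghchi and Guruswami \cite{CG17}. We use the following special case of a theorem of Li, who proves it for much smaller sets $A$ and $B$.

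\begin{theorem}[{\cite[Section~1.1]{Li23}}]\label{thm: li}
There is a constant $0<\rho<1$ such that, for all large $n$, there is a function $\mathrm{nm}\colon\{0,1\}^n\times\{0,1\}^n\to\{0,1\}^t$, with $t\geq\rho n$, which is computable in time polynomial in $n$ and has the following property. Let $x,y$ be independent and uniform on sets $A,B\subseteq\{0,1\}^n$ of size at least $2^{(1-\rho)n}$. Let $\phi,\psi$ be maps from $\{0,1\}^n$ to itself, at least one of which has no fixed point. Then
\[
\bigl(\mathrm{nm}(x,y),\ \mathrm{nm}(\phi x,\psi y)\bigr)\quad\text{and}\quad\bigl(w,\ \mathrm{nm}(\phi x,\psi y)\bigr)
\]
are at statistical distance at most $2^{-\rho n}$, where $w\in\{0,1\}^t$ is uniform and independent of $(x,y)$.
\end{theorem}

It will enter only through the next lemma.

\begin{lemma}\label{lem: coloring}
There is an absolute constant $a_0$ with the following property. Given a set $X$ of size $m$ and a set $\calC$ of size $K\geq2$, with $m\geq K^{a_0}$, one can compute in time polynomial in $m$ a map $\chi\colon X\times X\to\calC$ such that:
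\begin{enumerate}[label=(\roman*)]
\item for all $c\in\calC$ and $\alpha,\beta\colon X\to\bbR$,
\[
\Bigl|\sum_{\chi(x,y)=c}\alpha(x)\beta(y)-\frac{\sum\alpha\sum\beta}{K}\Bigr|\leq\frac{m}{K^3}\|\alpha\|_2\|\beta\|_2;
\]
\item for all $c,c'\in\calC$, all $A,B\subseteq X$ and all injections $\phi\colon A\to X$, $\psi\colon B\to X$, at least one of which has no fixed point,
\[
\#\{(x,y)\in A\times B:\chi(x,y)=c,\ \chi(\phi x,\psi y)=c'\}\leq\frac{|A||B|}{K^2}+\frac{m}{K^3}\sqrt{|A||B|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $X$ in $\{0,1\}^n$, where $m\leq2^n<2m$. Take $a_0\geq17/\rho$ large enough that Theorem~\ref{thm: li} applies to $n$. Identify $\calC$ with the residues modulo $K$, and let $\chi$ be the output of $\mathrm{nm}$, read as an integer and reduced modulo $K$. Put $\eta=2(K+1)m^{-\rho}$. Since $8(K+1)\leq K^5$, we have $4\eta\leq K^{-12}$.

Suppose first that $|A|,|B|\geq2^{(1-\rho)n}$, and let $(x,y)$ be uniform on $A\times B$. The residue of $w$ is within $K2^{-t}$ of uniform. Taking first coordinates in Theorem~\ref{thm: li}, we find that $\chi(x,y)$ is within $\eta/2$ of uniform. For $\phi,\psi$ as in (ii), the same holds for $\chi(\phi x,\psi y)$, because $\phi$ and $\psi$ are injective. Extend $\phi,\psi$ to $\{0,1\}^n$ without creating fixed points. Theorem~\ref{thm: li} now shows that $(\chi(x,y),\chi(\phi x,\psi y))$ is within $\eta$ of uniform on $\calC^2$. If instead $A$ or $B$ has fewer than $2^{(1-\rho)n}$ elements, then $|A||B|\leq\eta m^2$.

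In both cases the count in (ii) exceeds $|A||B|/K^2$ by at most
\[
\min\{\eta m^2,|A||B|\}\leq\eta^{1/2}m\sqrt{|A||B|},
\]
which proves (ii). In both cases, moreover, the entries of the matrix $M(x,y)=\mathbf 1[\chi(x,y)=c]-1/K$ have sum at most $\eta m^2$ in absolute value on $A\times B$. Hence $|\sum_{x,y}M(x,y)\alpha(x)\beta(y)|\leq4\eta m^2$ whenever $\alpha,\beta$ take values in $[-1,1]$. Therefore
\[
\|M\|_{\mathrm{op}}^4\leq\tr\bigl((MM^T)^2\bigr)=\sum_{x',y'}M(x',y')\sum_{x,y}M(x,y)M(x,y')M(x',y)\leq4\eta m^4,
\]
which proves (i).
\end{proof}

\section{From subspaces to permutations}\label{sec: inequality}

By \eqref{eq: gram}, we have to bound sums of products of entries of projections over pairs of edges. In this section we do so for three factors; further factors will be bounded by $1$. Hypothesis (a) below limits the approximate symmetries, (b) is an expansion property, and (c) bounds codegrees.

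\begin{proposition}\label{prop: inequality}
Let $E,E'$ be finite families of triples in $\Gamma$, with repetitions allowed, and let $Z\subseteq E\times E'$. Let $W$ be the set of ordered pairs $(e',e'')$ of distinct members of $E'$ with $e_3'=e_3''$. Assume that:
\begin{enumerate}[label=(\alph*)]
\item for all permutations $\phi,\psi$ of $\Gamma$, at most $M$ pairs $(e,e')\in Z$ satisfy $e_1'=\phi(e_1)$ and $e_2'=\psi(e_2)$;
\item for all nonnegative functions $\alpha,\beta$ on $\Gamma$,
\[
\sum_{e\in E}\alpha(e_1)\beta(e_2)\leq\Lambda\|\alpha\|_2\|\beta\|_2+\kappa\|\alpha\|_1\|\beta\|_1;
\]
\item for $i=1,2$, the fibers of the map $W\to\Gamma^2$, $(e',e'')\mapsto(e_i',e_i'')$, have at most $\mu$ elements.
\end{enumerate}
Then, for all orthogonal projections $P_1,P_2,P_3$ of $\bbC^\Gamma$,
\[
\Bigl(\sum_{(e,e')\in Z}\ \prod_{i=1}^3|P_i(e_i,e_i')|\Bigr)^2\leq|E|\,\bigl(M+\Lambda\mu N+\kappa|W|\bigr).
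\]
\end{proposition}

\begin{proof}
Write $Q(e,e')=|P_1(e_1,e_1')P_2(e_2,e_2')|$. Group the terms according to $e$ and $w=e_3'$. Since $\sum_{e,w}|P_3(e_3,w)|^2\leq|E|$ by \eqref{eq: rows}, the Cauchy--Schwarz inequality bounds the left-hand side by
\[
|E|\sum_{e,w}\Bigl(\sum_{\substack{e':\ (e,e')\in Z\\ e'_3=w}}Q(e,e')\Bigr)^2\leq|E|\,(S_1+S_2),
\]
where
\[
S_1=\sum_{(e,e')\in Z}Q(e,e')^2,\qquad S_2=\sum_{(e',e'')\in W}\ \sum_{e\in E}Q(e,e')Q(e,e'').
\]

By \eqref{eq: rows}, the matrix $(|P_i(u,u')|^2)$ becomes doubly stochastic when $1-P_i(u,u)$ is added to its $u$-th diagonal entry for each $u$. By Birkhoff's theorem, it is therefore bounded entrywise by a convex combination of permutation matrices. Applying this for $i=1,2$ and using (a), we get $S_1\leq M$.

To bound $S_2$, define
\[
\alpha_{u'u''}(u)=|P_1(u,u')P_1(u,u'')|,\qquad\beta_{u'u''}(u)=|P_2(u,u')P_2(u,u'')|.
\]
From \eqref{eq: rows} we get $\|\alpha_{u'u''}\|_1\leq1$ and
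\[
\sum_{u',u''}\|\alpha_{u'u''}\|_2^2=\sum_u\Bigl(\sum_{u'}|P_1(u,u')|^2\Bigr)^2\leq N,
\]
and likewise for $\beta$. By (b), then Cauchy--Schwarz and (c),
\begin{align*}
S_2&=\sum_{(e',e'')\in W}\ \sum_{e\in E}\alpha_{e_1'e_1''}(e_1)\beta_{e_2'e_2''}(e_2)\\
&\leq\Lambda\sum_{(e',e'')\in W}\|\alpha_{e_1'e_1''}\|_2\|\beta_{e_2'e_2''}\|_2+\kappa|W|\ \leq\ \Lambda\mu N+\kappa|W|.\qedhere
\end{align*}
\end{proof}

\section{A hypergraph without approximate symmetries}\label{sec: hypergraph}

In this section we construct a set $H\subseteq\Gamma^d$ and verify the hypotheses of Proposition~\ref{prop: inequality} for it. The first two coordinates of $H$ form a graph $G$, which is responsible for asymmetry. The remaining coordinates run along polynomial curves, which provide expansion and small codegrees.

\subsection{The construction}

Fix $d\geq3$ and an integer $a\geq\max\{2a_0,17\}$. For a prime $p>32ad$, set
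\[
q=p^{4d},\qquad m=q^a,\qquad N=m^8=p^{32ad}.
\]
Let $\Gamma=\bbF_N$, with its subfields $\bbF_p\subseteq\bbF_q\subseteq\bbF_m$. Choose a basis $\omega_0=1,\omega_1,\dots,\omega_7$ of $\Gamma$ over $\bbF_m$, and let $\Omega$ be the span of $\omega_1,\dots,\omega_7$. Thus $\Gamma=\bbF_m\oplus\Omega$ and $m|\Omega|=N$. In expressions such as $x+g$ and $y+h$, it is understood that $x,y\in\bbF_m$ and $g,h\in\Omega$.

We use three injective, nondegenerate curves:
\begin{align*}
\gamma&\colon\bbF_m\to\Gamma,&\gamma(z)&=z^2\omega_0+z^3\omega_1+\cdots+z^9\omega_7,\\
b&\colon\bbF_q\to\Omega,&b(r)&=(r,r^2,\dots,r^{7a}),\\
\nu&\colon\bbF_p\to\Gamma,&\nu(t)&=(t,t^2,\dots,t^{32ad}).
\end{align*}
The last two are written in a basis of $\Omega$ over $\bbF_q$ and a basis of $\Gamma$ over $\bbF_p$. By the Vandermonde determinant, any six of the vectors $\gamma(z)$ with $z\neq0$ are linearly independent over $\bbF_m$, and any six of the vectors $(1,b(r))\in\bbF_q\oplus\Omega$ are linearly independent over $\bbF_q$.

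Let $\calC=\bbF_q^\times\times\bbF_q$ and $K=|\calC|=q(q-1)$. Let $\chi\colon\bbF_m\times\bbF_m\to\calC$ be given by Lemma~\ref{lem: coloring}. Each $c=(\lambda,r)\in\calC$ defines a permutation $\sigma_c$ of $\Gamma$, which preserves $\Omega$, by
\[
\sigma_c(y+g)=y+\lambda g+b(r).
\]
For $u=x+g\in\Gamma$ and $z\in\bbF_m^\times$, put $v(u,z)=\sigma_{\chi(x,x+z)}(u+z)$. The pairs $(u,v(u,z))$ are distinct and form the set
\[
G=\bigl\{(x+g,\ y+\sigma_{\chi(x,y)}g):x\neq y\in\bbF_m,\ g\in\Omega\bigr\}.
\]

Next we choose multipliers for $\gamma$. Let
\begin{align*}
\calS&=\{x+\lambda b(r):x\in\bbF_m,\ \lambda,r\in\bbF_q\},\\
\calD&=\Bigl\{\textstyle\sum_{j=1}^3\lambda_j\bigl(\gamma(z_j')-\gamma(z_j'')\bigr):\lambda_j\in\bbF_q,\ z_j',z_j''\in\bbF_m^\times\Bigr\},
\end{align*}
and let $\calS_6$ be the set of sums of six elements of $\calS$. Call $\theta\in\Gamma$ \emph{admissible} if $\theta\xi\notin\calS_6$ for every nonzero $\xi\in\calD$. Admissible elements are nonzero. Since $|\calS_6|\leq mq^{12}$ and $|\calD|\leq m^6q^3$, at most $m^7q^{15}$ elements are not admissible. As $p(m^7q^{15}+dp)<N$, we can choose, one after another, pairwise disjoint translates $\Theta_3,\dots,\Theta_d$ of $\nu(\bbF_p)$ that consist of admissible elements. Put $\Theta=\Theta_3\times\cdots\times\Theta_d$.

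\begin{definition}\label{def: H}
For $\theta=(\theta_3,\dots,\theta_d)\in\Theta$, let
\[
H_\theta=\bigl\{\bigl(u,\ v(u,z),\ u+\theta_3\gamma(z),\ \dots,\ u+\theta_d\gamma(z)\bigr):u\in\Gamma,\ z\in\bbF_m^\times\bigr\}\subseteq\Gamma^d,
\]
and let $H=\bigcup_{\theta\in\Theta}H_\theta$.
\end{definition}

Projection to the first two coordinates is a bijection $H_\theta\to G$. The union defining $H$ is disjoint, because $\gamma(z)\neq0$. Hence
\[
|H_\theta|=(m-1)N,\qquad|H|=p^{d-2}(m-1)N.
\]
The field, the bases and the sets $\Theta_l$ can be found by exhaustive search, so $H$ is computable in time polynomial in $N$.

\subsection{Expansion and codegrees}

For $\alpha\colon\Gamma\to\bbR$, define $\bar\alpha\colon\Omega\to\bbR$ by $\bar\alpha(g)=\frac1m\sum_{x}\alpha(x+g)$. Then $\|\bar\alpha\|_2^2\leq\|\alpha\|_2^2/m$.

\begin{lemma}\label{lem: G mixing}
For all $\alpha,\beta\colon\Gamma\to\bbR$,
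\begin{align}
\sum_{(u,v)\in G}\alpha(u)\beta(v)&=\frac{m^2}{K}\sum_{c\in\calC}\sum_{g\in\Omega}\bar\alpha(g)\bar\beta(\sigma_cg)+O\bigl(mK^{-2}\|\alpha\|_2\|\beta\|_2\bigr)\label{eq: quotient}\\
&=\frac mN\sum\alpha\sum\beta+O\bigl(mq^{-1/2}\|\alpha\|_2\|\beta\|_2\bigr).\label{eq: G mixing}
\end{align}
\end{lemma}

\begin{proof}
Allowing $x=y$ in the definition of $G$ adds the graph of a permutation of $\Gamma$. This changes the sum by at most $\|\alpha\|_2\|\beta\|_2$, which is acceptable because $m\geq K^2$. For each $c$ and $g$, apply Lemma~\ref{lem: coloring}(i) to the functions $x\mapsto\alpha(x+g)$ and $y\mapsto\beta(y+\sigma_cg)$. Summing the errors over $g$ by Cauchy--Schwarz, and then over $c$, gives \eqref{eq: quotient}. For each $\lambda\in\bbF_q^\times$, Lemma~\ref{lem: weil} for the curve $b$ gives
\[
\frac1q\sum_{r}\sum_g\bar\alpha(g)\bar\beta(\lambda g+b(r))=\frac{\sum\bar\alpha\sum\bar\beta}{|\Omega|}+O\bigl(q^{-1/2}\|\bar\alpha\|_2\|\bar\beta\|_2\bigr).
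\]
Averaging over $\lambda$ gives \eqref{eq: G mixing}.
\end{proof}

\begin{lemma}\label{lem: other pairs}
Let $\theta\in\Theta$ and let $i,j$ be distinct indices with $\{i,j\}\neq\{1,2\}$. For all nonnegative functions $\alpha,\beta$ on $\Gamma$,
\[
\sum_{e\in H_\theta}\alpha(e_i)\beta(e_j)\leq9K\sqrt m\,\|\alpha\|_2\|\beta\|_2+\frac{Km}N\|\alpha\|_1\|\beta\|_1 .
\]
\end{lemma}

\begin{proof}
Put $\theta_1=0$. If $2\notin\{i,j\}$, then $\theta_j\neq\theta_i$, and the sum is at most
\[
\sum_{w\in\Gamma}\sum_{z\in\bbF_m}\alpha(w)\,\beta\bigl(w+(\theta_j-\theta_i)\gamma(z)\bigr).
\]
Otherwise we may assume that $i=2$ and $j\geq3$. Substituting $w=u+z$, the sum is at most
\[
\sum_{c\in\calC}\sum_{w\in\Gamma}\sum_{z\in\bbF_m}\alpha(\sigma_cw)\,\beta\bigl(w+\theta_j\gamma(z)-z\bigr).
\]
For $\tau\neq0$, the coefficients of $z^2,\dots,z^9$ in $\tau\gamma(z)$ form a basis of $\Gamma$ over $\bbF_m$. So the curves $\tau\gamma(z)$ and $\tau\gamma(z)-z$ are nondegenerate of degree $9$, and Lemma~\ref{lem: weil} applies.
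\end{proof}

We will use the following observation twice. Write $[i]$ for the standard basis vector of $\bbF_q^I$ indexed by $i\in I$.

\begin{remark}\label{rmk: sparse}
Suppose that each vector of a family in $\bbF_q^I$ has at most two nonzero coordinates, and that any three of the vectors are linearly dependent. Then the span of the family is generated by at most two of its members. Hence the union of all the supports has at most four elements.
\end{remark}

\begin{lemma}\label{lem: codegree}
Let $\theta\in\Theta$, $i\in\{1,2\}$ and $w',w''\in\Gamma$. There are at most $12$ ordered pairs of distinct elements $e',e''\in H_\theta$ with $e_3'=e_3''$, $e_i'=w'$ and $e_i''=w''$.
\end{lemma}

\begin{proof}
Let $e\in H_\theta$ have parameters $(u,z)$, with $u=x+g$, $y=x+z$ and $\chi(x,y)=(\lambda,r)$. Then $e_1=u$ and $e_2=y+\lambda g+b(r)$. For either value of $i$, it follows that
\[
u\in\bbF_q\,e_i+\calS .
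\]
Moreover, $e$ is determined by $e_i$ and $z$. For $i=2$, one recovers in turn $y$, $x$, $(\lambda,r)$ and $g$.

Now let $(e',e'')$ be a pair as in the statement, with parameters $(u',z')$ and $(u'',z'')$. Then
\[
\theta_3\bigl(\gamma(z')-\gamma(z'')\bigr)=u''-u'\in\bbF_qw'+\bbF_qw''+\calS+\calS,
\]
and $z'\neq z''$ because $e'\neq e''$. Take three such pairs. Since $\bbF_qw'+\bbF_qw''$ has dimension at most two, and $\calS$ is stable under scalars in $\bbF_q$, there are $\lambda_1,\lambda_2,\lambda_3\in\bbF_q$, not all zero, with
\[
\theta_3\sum_{j=1}^3\lambda_j\bigl(\gamma(z_j')-\gamma(z_j'')\bigr)\in\calS_6 .
\]
As $\theta_3$ is admissible, the sum is zero. By the independence of any six nonzero values of $\gamma$, we get $\sum_j\lambda_j([z_j']-[z_j''])=0$. By Remark~\ref{rmk: sparse}, all the parameters $z',z''$ that occur lie in a set of size four. This leaves at most $12$ ordered pairs $(z',z'')$, and each determines $(e',e'')$.
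\end{proof}

\subsection{Approximate symmetries}

We first compare $G$ with itself.

\begin{proposition}\label{prop: rigid}
For all permutations $\phi,\psi$ of $\Gamma$, the number of $(u,v)\in G$ such that $(\phi u,\psi v)\in G$ and $(\phi u,\psi v)\neq(u,v)$ is $O(q^{-1/2}mN)$.
\end{proposition}

\begin{proof}
For $g,g',h,h'\in\Omega$, let
\[
A_{gg'}=\{x\in\bbF_m:\phi(x+g)\in\bbF_m+g'\},\qquad B_{hh'}=\{y\in\bbF_m:\psi(y+h)\in\bbF_m+h'\}.
\]
The rule $\phi(x+g)=x'+g'$ defines an injection $x\mapsto x'$ from $A_{gg'}$ to $\bbF_m$. Likewise $\psi$ defines an injection $y\mapsto y'$ on $B_{hh'}$. The matrices
\[
\alpha(g,g')=|A_{gg'}|/m,\qquad\beta(h,h')=|B_{hh'}|/m
\]
are doubly stochastic. Write an element to be counted as $(x+g,y+h)$, and its image as $(x'+g',y'+h')$. With $c=\chi(x,y)$ and $c'=\chi(x',y')$, we have
\[
h=\sigma_cg,\qquad h'=\sigma_{c'}g',\qquad(x,y)\in A_{gg'}\times B_{hh'} .
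\]
There are two cases.

\smallskip
(1) \underline{$(x',y')\neq(x,y)$}. Fix $c,c',g,g'$, and hence $h,h'$. The pairs $(x,y)$ in question lie in two disjoint rectangles inside $A_{gg'}\times B_{hh'}$: the one where $x'\neq x$, and the one where $x'=x$ and $y'\neq y$. Lemma~\ref{lem: coloring}(ii) applies to both. So the number of pairs is at most
\[
\frac{m^2}{K^2}\,\alpha(g,g')\beta(h,h')+\frac{m^2}{K^3}\bigl(\alpha(g,g')+\beta(h,h')\bigr).
\]
For fixed $g'$ and $\lambda'$, the map $r'\mapsto\lambda'g'+b(r')$ is injective, so $\sum_{c'}\beta(h,\sigma_{c'}g')\leq q$. Summing over $c',g',g,c$, we find that this case contributes at most
\[
\frac{m^2}{K^2}\,qK|\Omega|+\frac{m^2}{K^3}\,2K^2|\Omega|=O(mN/q).
\]

(2) \underline{$(x',y')=(x,y)$}. Then $c'=c$. Moreover $g'\neq g$, since otherwise $h'=h$ and the element is fixed. By Lemma~\ref{lem: coloring}(i), the number of pairs $(x,y)$ for fixed $c,g,g'$ is at most
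\[
\frac{m^2}K\,\alpha(g,g')\beta(h,h')+\frac{m^2}{K^3}\bigl(\alpha(g,g')+\beta(h,h')\bigr).
\]
The second terms add up to at most $2mN/K^2$. For the first terms, write $g'=g+t$ with $t\neq0$, and put $\alpha_t(g)=\alpha(g,g+t)$ and $\beta_t(h)=\beta(h,h+t)$. If $c=(\lambda,r)$, then $h'=h+\lambda t$. By Lemma~\ref{lem: weil}, the first terms add up to
\begin{multline*}
\frac{m^2}K\sum_{\lambda}\sum_{t\neq0}\sum_r\sum_g\alpha_t(g)\beta_{\lambda t}(\lambda g+b(r))\\
\leq\frac{m^2}{q-1}\sum_\lambda\sum_{t\neq0}\Bigl(\frac{\|\alpha_t\|_1\|\beta_{\lambda t}\|_1}{|\Omega|}+O(q^{-1/2})\|\alpha_t\|_2\|\beta_{\lambda t}\|_2\Bigr).
\end{multline*}
We have $\sum_t\|\alpha_t\|_2^2\leq\sum_t\|\alpha_t\|_1=|\Omega|$, and likewise for $\beta$. For $t\neq0$ the vectors $\lambda t$ are distinct, so $\sum_\lambda\|\beta_{\lambda t}\|_1\leq|\Omega|$. The right-hand side is therefore at most
\[
m^2|\Omega|\Bigl(\frac1{q-1}+O(q^{-1/2})\Bigr)=O(q^{-1/2}mN).\qedhere
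\]
\end{proof}

A monomial does not record the order of its factors, so we must also compare $G$ with every other ordered pair of coordinates of $H_\theta$, including the transpose of $G$. They are distinguished as follows. The first coordinate of $G$ can be partitioned into small sets with few neighbors. No other ordered pair of coordinates has such sets.

\begin{lemma}\label{lem: small sets}
Let $\theta\in\Theta$ and let $i,j$ be distinct indices with $(i,j)\neq(1,2)$. If $S,S'\subseteq\Gamma$ satisfy $|S|\leq mq$ and $|S'|\leq mq^2$, then
\[
\#\{e\in H_\theta:e_i\in S,\ e_j\in S'\}=O(m^2q^{1/2}).
\]
\end{lemma}

\begin{proof}
If $(i,j)\neq(2,1)$, Lemma~\ref{lem: other pairs} bounds the count by $9Km^{3/2}q^{3/2}+Km^3q^3/N$. This is $O(m^2)$, since $K<q^2$ and $m\geq q^{17}$.

Let $(i,j)=(2,1)$. Put $s=\overline{\mathbf 1_S}$ and $s'=\overline{\mathbf 1_{S'}}$. These functions take values in $[0,1]$, with $\sum s\leq q$ and $\sum s'\leq q^2$. By \eqref{eq: quotient}, the count equals
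\begin{equation}\label{eq: transpose}
\frac{m^2}K\sum_{g}s'(g)n(g)+O(m^2),\qquad\text{where }n(g)=\sum_{c\in\calC}s(\sigma_cg).
\end{equation}
For $h,h'\in\Omega$, let $R(h,h')$ be the number of triples $(g,c,c')$ with $g\neq0$, $\sigma_cg=h$ and $\sigma_{c'}g=h'$. For such a triple, write $c=(\lambda,r)$, $c'=(\lambda',r')$ and $\tau=\lambda/\lambda'$. Then $h-b(r)=\tau(h'-b(r'))$, that is,
\[
(1,b(r))-\tau\,(1,b(r'))=(1,h)-\tau\,(1,h').
\]
The right-hand side lies in a fixed space of dimension at most two, and any six vectors $(1,b(r))$ are independent. Hence any three of the vectors $[r]-\tau[r']$ obtained in this way are dependent. Such a vector has support $\{r,r'\}$ unless $r=r'$ and $\tau=1$, which forces $h=h'$. By Remark~\ref{rmk: sparse}, there are at most $16$ pairs $(r,r')$ if $h\neq h'$, and at most $16+q$ if $h=h'$. Given $(r,r')$, the scalar $\lambda$ determines $g$, and then $\lambda'$, because $g\neq0$. Thus $R(h,h')\leq16q+q^2\,\mathbf 1[h=h']$, and
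\[
\sum_{g\neq0}n(g)^2=\sum_{h,h'}s(h)s(h')R(h,h')\leq17q^3 .
\]
Since $n(0)\leq K$ and $\|s'\|_2\leq q$, we obtain $\sum_gs'(g)n(g)\leq K+\sqrt{17}\,q^{5/2}$. The claim follows from \eqref{eq: transpose}.
\end{proof}

\begin{proposition}\label{prop: other orders}
Let $\theta\in\Theta$ and let $i,j$ be distinct indices with $(i,j)\neq(1,2)$. For all permutations $\phi,\psi$ of $\Gamma$, the number of $e\in H_\theta$ with $(\phi e_i,\psi e_j)\in G$ is $O(q^{-1/2}mN)$.
\end{proposition}

\begin{proof}
The group $\bbF_q^\times$ has $O(|\Omega|/q)$ orbits on $\Omega$. For an orbit $Y$, put
\[
S_Y=\bbF_m+Y,\qquad S_Y'=\bbF_m+Y+b(\bbF_q).
\]
Then $|S_Y|\leq mq$, $|S_Y'|\leq mq^2$, and $G\subseteq\bigcup_YS_Y\times S_Y'$. Apply Lemma~\ref{lem: small sets} to $\phi^{-1}(S_Y)$ and $\psi^{-1}(S_Y')$, and sum over $Y$. The total is $O(m^2|\Omega|q^{-1/2})$.
\end{proof}

\section{Forms of large slice rank and strength}\label{sec: main}

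We can now prove the main result.

\begin{theorem}\label{thm: main}
For every $d\geq3$ there are constants $\delta,C>0$ and a deterministic algorithm which, given $N$, computes in time polynomial in $N$ a nonzero form $f_{N,d}$ of degree $d$ in $N$ variables, with coefficients in $\{0,1\}$, such that
\[
\biggl|\frac{\|f_{N,d}\|_\bfL^2}{\|f_{N,d}\|^2}-\prod_{l=1}^d\frac{\dim L_l}N\biggr|\leq CN^{-d\delta}
\]
for every tuple $\bfL=(L_1,\dots,L_d)$ of subspaces of $\bbC^N$.
\end{theorem}

We keep the notation of Section~\ref{sec: hypergraph}. The next two lemmas treat the diagonal and the off-diagonal terms.

\begin{lemma}\label{lem: diagonal}
Let $\alpha_1,\dots,\alpha_d\colon\Gamma\to[0,1]$ have mean values $\eps_1,\dots,\eps_d$. Then
\[
\sum_{e\in H}\prod_{l=1}^d\alpha_l(e_l)=|H|\bigl(\eps_1\cdots\eps_d+O(p^{-1/2})\bigr).
\]
\end{lemma}

\begin{proof}
For $l\geq3$ and $z\in\bbF_m^\times$, put $\alpha_{l,z}(u)=\frac1p\sum_{\theta_l\in\Theta_l}\alpha_l(u+\theta_l\gamma(z))$. The sum equals
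\[
p^{d-2}\sum_{z}\sum_u\alpha_1(u)\,\alpha_2(v(u,z))\prod_{l\geq3}\alpha_{l,z}(u).
\]
The set $\Theta_l\gamma(z)$ is a translate of the image of the nondegenerate curve $t\mapsto\nu(t)\gamma(z)$ over $\bbF_p$. By Lemma~\ref{lem: weil}, $\|\alpha_{l,z}-\eps_l\|_2=O(p^{-1/2}N^{1/2})$, and hence $\|\alpha_{l,z}-\eps_l\|_1=O(p^{-1/2}N)$. All factors lie in $[0,1]$, so replacing each $\alpha_{l,z}$ by $\eps_l$ changes the sum by $O(p^{-1/2}|H|)$. Finally, \eqref{eq: G mixing} gives
\[
\sum_{(u,v)\in G}\alpha_1(u)\alpha_2(v)=mN\bigl(\eps_1\eps_2+O(q^{-1/2})\bigr).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem: off diagonal}
Let $P_1,\dots,P_d$ be orthogonal projections of $\bbC^\Gamma$ and let $\pi\in\frakS_d$. Then
\[
\sum_{(e,e')}\ \prod_{l=1}^d|P_l(e_{\pi(l)},e_l')|=O(p^{-2}|H|),
\]
where the sum is over all $(e,e')\in H\times H$ if $\pi\neq\id$, and over those with $e\neq e'$ if $\pi=\id$.
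\end{lemma}

\begin{proof}
Fix $\theta,\theta'\in\Theta$. We show that the pairs in $H_\theta\times H_{\theta'}$ contribute $O(q^{-1/4}mN)$. This suffices, because there are $p^{2(d-2)}$ choices of $(\theta,\theta')$ and $q^{-1/4}=p^{-d}$.

Put $(i,j)=(\pi(1),\pi(2))$. If $(i,j)\neq(1,2)$, let $Z=H_\theta\times H_{\theta'}$. If $(i,j)=(1,2)$, let $Z$ consist of the pairs with $(e_1,e_2)\neq(e_1',e_2')$. We apply Proposition~\ref{prop: inequality} to $Z$ and the families
\[
E=\bigl((e_{\pi(1)},e_{\pi(2)},e_{\pi(3)})\bigr)_{e\in H_\theta},\qquad E'=\bigl((e_1',e_2',e_3')\bigr)_{e'\in H_{\theta'}} .
\]
An element of $H_{\theta'}$ is determined by its image in $G$. So (a) holds with $M=O(q^{-1/2}mN)$, by Propositions~\ref{prop: rigid} and~\ref{prop: other orders}. By Lemmas~\ref{lem: G mixing} and~\ref{lem: other pairs}, (b) holds with $\Lambda=O(q^{-1/2}m)$ and $\kappa=Km/N$. By Lemma~\ref{lem: codegree}, (c) holds with $\mu=12$. Each element of $\Gamma$ is the third coordinate of exactly $m-1$ elements of $H_{\theta'}$, so $|W|\leq m^2N$. Bounding the factors with $l\geq4$ by $1$, we find that the square of the contribution of $Z$ is at most
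\[
mN\bigl(O(q^{-1/2}mN)+Km^3\bigr)=O(q^{-1/2}m^2N^2),
\]
as required.

It remains to consider the pairs outside $Z$. For these, $\pi$ fixes $1$ and $2$, and $e,e'$ have the same parameters $(u,z)$. Suppose that $\theta_{\pi(l)}=\theta_l'$ for all $l\geq3$. The sets $\Theta_l$ are disjoint, so $\pi=\id$ and $\theta=\theta'$. Then $e=e'$, and these pairs are excluded from the sum. Otherwise $\tau=\theta_l'-\theta_{\pi(l)}$ is nonzero for some $l\geq3$. Keep only the $l$-th factor and substitute $w=u+\theta_{\pi(l)}\gamma(z)$. The contribution is at most
\[
\sum_{w\in\Gamma}\sum_{z\in\bbF_m^\times}|P_l(w,w+\tau\gamma(z))|\leq N\sqrt m,
\]
by \eqref{eq: rows} and the injectivity of $\gamma$. This is also $O(q^{-1/4}mN)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Suppose first that $N=p^{32ad}$ for a large prime $p$. Let
\[
F=\sum_{e\in H}x_{e_1}\cdots x_{e_d}.
\]
Its symmetric $d$-linear form is $\frac1{d!}\sum_{\pi\in\frakS_d}\sum_{e\in H}T_{(e_{\pi(1)},\dots,e_{\pi(d)})}$. Let $P_l$ be the projection onto $L_l$ and put $\eps_l=\dim L_l/N$. By \eqref{eq: gram},
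\[
\|F\|_\bfL^2=\frac1{(d!)^2}\sum_{\pi,\pi'\in\frakS_d}\ \sum_{e,e'\in H}\ \prod_{l=1}^dP_l(e_{\pi(l)},e'_{\pi'(l)}).
\]
For each $(\pi,\pi')$, reorder the projections by $\pi'$ and apply Lemma~\ref{lem: off diagonal} to $\pi\pi'^{-1}$. Up to an error $O(p^{-2}|H|)$, only the terms with $\pi=\pi'$ and $e=e'$ remain. The diagonal of $P_l$ takes values in $[0,1]$ and has mean $\eps_l$. Lemma~\ref{lem: diagonal} therefore gives
\begin{equation}\label{eq: F}
\|F\|_\bfL^2=\frac{|H|}{d!}\bigl(\eps_1\cdots\eps_d+O(p^{-1/2})\bigr).
\end{equation}

Write $F=\sum_Ic_Ix^I$, and let $f$ be the sum of the monomials $x^I$ with $c_I\geq1$. We have $\sum_Ic_I=|H|$. By \eqref{eq: bombieri}, and by \eqref{eq: F} with every $L_l=V^*$,
\[
d!\,\|F-f\|^2=\sum_{c_I\geq1}I!\,(c_I-1)^2\leq\sum_I(I!\,c_I^2-c_I)=d!\,\|F\|^2-|H|=O(p^{-1/2}|H|).
\]
Since $\|F-f\|_\bfL\leq\|F-f\|$, it follows that
\begin{equation}\label{eq: f}
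\|f\|_\bfL^2=\frac{|H|}{d!}\bigl(\eps_1\cdots\eps_d+O(p^{-1/4})\bigr).
\end{equation}

Now let $N$ be any large integer. By Bertrand's postulate there is a prime $p$ such that $N'=p^{32ad}$ satisfies $N\leq N'\leq2^{32ad}N$. Construct $f$ in $N'$ variables, and obtain $f_{N,d}$ by setting all but $N$ of them to zero. Apply \eqref{eq: f} to subspaces $L_1,\dots,L_d$ of $\bbC^N\subseteq\bbC^{N'}$, and also to the tuple $(\bbC^N,\dots,\bbC^N)$. Since $N/N'$ is bounded below, $f_{N,d}$ is nonzero, and
\[
\frac{\|f_{N,d}\|_\bfL^2}{\|f_{N,d}\|^2}=\frac{\prod_l(\dim L_l/N')+O(p^{-1/4})}{(N/N')^d+O(p^{-1/4})}=\prod_{l=1}^d\frac{\dim L_l}N+O(p^{-1/4}).
\]
This is the claim with $\delta=1/(128ad^2)$. For the finitely many remaining values of $N$, take any monomial and enlarge $C$.
\end{proof}

\begin{corollary}\label{cor: strength}
For every $d\geq3$, the form $f_{N,d}$ vanishes on no subspace of $\bbC^N$ of dimension greater than $C^{1/d}N^{1-\delta}$. Hence
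\[
\slrk(f_{N,d})\geq N-C^{1/d}N^{1-\delta}.
\]
In particular, the explicit cubics $f_{N,3}$ satisfy
\[
\ustr(f_{N,3})=\str(f_{N,3})=N-O(N^{1-\delta}).
\]
\end{corollary}

\begin{proof}
If $f_{N,d}|_L=0$, then Theorem~\ref{thm: main} gives $(\dim L/N)^d\leq CN^{-d\delta}$. Now apply Proposition~\ref{prop: fano}.
\end{proof}

Theorem~\ref{thm: main} also determines how far $f_{N,d}$ is from each secant variety. Let $\widehat\sigma_r\subseteq S^dV$ be the affine cone over $\sigma_r(\calR^1)$.

\begin{corollary}\label{cor: distance}
Let $1\leq r\leq N$. Every nonzero $f\in S^dV$ satisfies
\[
\frac{\dist(f,\widehat\sigma_r)^2}{\|f\|^2}\leq\Bigl(1-\frac rN\Bigr)^d+O(N^{-1}),
\]
and the form $f_{N,d}$ satisfies
\[
\frac{\dist(f_{N,d},\widehat\sigma_r)^2}{\|f_{N,d}\|^2}\geq\Bigl(1-\frac rN\Bigr)^d-CN^{-d\delta}.
\]
\end{corollary}

\begin{proof}
Let $P_L$ be the orthogonal projection onto $L$. The map $f\mapsto f\circ P_L$ is an orthogonal projection of $S^dV$, whose kernel consists of the forms vanishing on $L$. By Proposition~\ref{prop: fano}, $\dist(f,\widehat\sigma_r)$ is therefore the minimum of $\|f|_L\|$ over the subspaces $L$ of dimension $k=N-r$. The second inequality now follows from Theorem~\ref{thm: main}. For the first, average the projections $f\mapsto f\circ P_L$ over the Grassmannian. By Schur's lemma for the unitary group, the average is a scalar. Taking traces shows that this scalar is
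\[
\binom{k+d-1}d\Big/\binom{N+d-1}d=(k/N)^d+O(N^{-1}).
\]
The minimum of $\|f|_L\|^2/\|f\|^2$ is at most this average.
\end{proof}

\begin{remark}
We record three further consequences.
\begin{enumerate}[label=(\roman*),leftmargin=2\parindent]
\item Let $T$ be the trilinear form of $f_{N,3}$. If $L_1,L_2\subseteq\bbC^N$ have dimension at least $N^{1-\delta}$, then the linear forms $T(v,w,\cdot)$, with $v\in L_1$ and $w\in L_2$, span a subspace of codimension at most $CN^{1-\delta}$. To see this, take $L_3$ in Theorem~\ref{thm: main} to be their common kernel. Bilinear maps that preserve rank are studied, in a different range of parameters, in \cite{FG15}.
\item Only the terms with $\pi=\pi'$ contribute to the main term of \eqref{eq: F}. So the same estimate holds if $\sum_{e\in H}T_e$ is antisymmetrized instead of symmetrized. This gives explicit alternating $d$-linear forms whose totally isotropic subspaces have dimension $O(N^{1-\delta})$. See \cite{CXY26} for the corresponding extremal problem.
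\item Each of the two inner layers of a homogeneous algebraic branching program for a cubic $f$ has at least $\str(f)$ vertices \cite{GGIL22}. Thus $f_{N,3}$ needs $2N-o(N)$ inner vertices, while $2N$ suffice for every cubic.
\end{enumerate}
\end{remark}

The method has clear limits. The exponent $\delta$ is very small, while a general cubic vanishes only on subspaces of dimension $O(\sqrt N)$. The proof uses positivity of Hermitian forms, so it gives nothing in a fixed positive characteristic, and it does not produce polynomial equations for $\sigma_r(\calR^1)$. Finally, for $d\geq4$ we bound the slice rank and not the strength. An ideal generated by linear forms has a simple orthogonal complement in each degree, and we have no substitute for this when the generators have higher degree.

\begin{question}
For $d\geq4$, is $\ustr(f_{N,d})=N-o(N)$? Are there explicit cubics of strength $N-N^{1/2+o(1)}$?
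\end{question}

\begin{thebibliography}{BBOV23}

\bibitem[AH20]{AH20}
T.~Ananyan and M.~Hochster.
Small subalgebras of polynomial rings and Stillman's conjecture.
\emph{J. Amer. Math. Soc.}, 33(1):291--309, 2020.

\bibitem[BBOV23]{BBOV23}
E.~Ballico, A.~Bik, A.~Oneto, and E.~Ventura.
Strength and slice rank of forms are generically equal.
\emph{Israel J. Math.}, 254(1):275--291, 2023.

\bibitem[BDE19]{BDE19}
A.~Bik, J.~Draisma, and R.~H. Eggermont.
Polynomials and tensors of bounded strength.
\emph{Commun. Contemp. Math.}, 21(7):1850062, 2019.

\bibitem[BK12]{BK12}
E.~Ben-Sasson and S.~Kopparty.
Affine dispersers from subspace polynomials.
\emph{SIAM J. Comput.}, 41(4):880--914, 2012.

\bibitem[CG17]{CG17}
M.~Cheraghchi and V.~Guruswami.
Non-malleable coding against bit-wise and split-state tampering.
\emph{J. Cryptology}, 30(1):191--241, 2017.

\bibitem[CXY26]{CXY26}
Q.~Chen, Z.~Xu, and K.~Ye.
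Tur\'an problems for multilinear maps.
arXiv:2603.00715, 2026.

\bibitem[CZ26]{CZ26}
Q.~Chen and Y.~Zhao.
Lower bounds on the strength of the determinant.
arXiv:2607.21015, 2026.

\bibitem[DES17]{DES17}
H.~Derksen, R.~H. Eggermont, and A.~Snowden.
Topological noetherianity for cubic polynomials.
\emph{Algebra Number Theory}, 11(9):2197--2212, 2017.

\bibitem[DM98]{DM98}
O.~Debarre and L.~Manivel.
Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection compl\`ete.
\emph{Math. Ann.}, 312:549--574, 1998.

\bibitem[FG15]{FG15}
M.~A. Forbes and V.~Guruswami.
Dimension expanders via rank condensers.
In \emph{APPROX/RANDOM 2015}, volume~40 of \emph{LIPIcs}, pages 800--814, 2015.

\bibitem[FGOV25]{FGOV25}
C.~Flavi, F.~Gesmundo, A.~Oneto, and E.~Ventura.
Polynomials of small slice rank and strength.
arXiv preprint, September 2025.

\bibitem[FW95]{FW95}
J.~Friedman and A.~Wigderson.
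On the second eigenvalue of hypergraphs.
\emph{Combinatorica}, 15(1):43--65, 1995.

\bibitem[GGIL22]{GGIL22}
F.~Gesmundo, P.~Ghosal, C.~Ikenmeyer, and V.~Lysikov.
Degree-restricted strength decompositions and algebraic branching programs.
In \emph{FSTTCS 2022}, volume 250 of \emph{LIPIcs}, pages 20:1--20:15, 2022.

\bibitem[GW22]{GW22}
O.~Goldreich and A.~Wigderson.
Robustly self-ordered graphs: constructions and applications to property testing.
\emph{TheoretiCS}, 1, article~1, 2022.

\bibitem[Kum19]{Kum19}
M.~Kumar.
A quadratic lower bound for homogeneous algebraic branching programs.
\emph{Comput. Complexity}, 28(3):409--435, 2019.

\bibitem[Li23]{Li23}
X.~Li.
Two source extractors for asymptotically optimal entropy, and (many) more.
In \emph{64th IEEE Symposium on Foundations of Computer Science (FOCS)}, 2023. arXiv:2303.06802.

\bibitem[LN97]{LN97}
R.~Lidl and H.~Niederreiter.
\emph{Finite fields}.
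Cambridge University Press, second edition, 1997.

\bibitem[Sch85]{Sch85}
W.~M. Schmidt.
The density of integer points on homogeneous varieties.
\emph{Acta Math.}, 154:243--296, 1985.

\end{thebibliography}

\end{document}
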